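\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}
\newtheorem{fact}{Fact}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Stab}{\operatorname{Stab}}
\begin{document}
\title{On integral curvature inequalities with no local proof}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether an inequality between curvature integrals, valid on all
closed Riemannian manifolds, can always be proven by adding a divergence
and checking a sign pointwise. We show that the answer is negative in
every dimension $n\ge4$. It remains negative if one allows arbitrary
smooth natural vector fields of any order, and if one accepts a fixed
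loss in the inequality.
\end{abstract}

\section{Introduction}
\subsection{Outline of the problem.}

Let $(M,g)$ be a Riemannian $n$-manifold, with curvature tensor $\Rm$ and
scalar curvature $S$. By a {\it scalar invariant} we mean a finite real
linear combination of the constant $1$ and of complete contractions
\begin{equation}\label{contr}
\operatorname{contr}(\nabla^{m_1}\Rm\otimes\dots\otimes\nabla^{m_r}\Rm).
\end{equation}
Terms of different weights are allowed. A {\it natural vector field} $X$
is one whose components in an orthonormal frame are a smooth
$O(n)$-equivariant function of $\Rm,\nabla\Rm,\dots,\nabla^k\Rm$, for some
$k$. This function need not be a polynomial.

The Bochner method proves an inequality $\int_M P\,dV\ge c\Vol(M)$ on
closed manifolds by finding a natural vector field $X$ with
\begin{equation}\label{local}
P+\dv X\ge c
\end{equation}
at every point, for every metric. We call (\ref{local}) a {\it local
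proof}. This covers any finite sequence of integrations by parts,
commutations of derivatives, Bianchi identities and pointwise estimates.

For {\it identities} the method is complete. By a theorem of Gilkey
\cite{G}, a scalar invariant whose integral always vanishes is a
divergence. We are concerned with the counterpart for inequalities, in
the following generous form.

\begin{question}\label{q}
Suppose that $\int_MP\,dV\ge c\Vol(M)$ on all closed Riemannian
$n$-manifolds, and let $\epsilon>0$. Does the weaker inequality with
constant $c-\epsilon$ have a local proof?
\end{question}

In this paper we show:

\begin{theorem}\label{main}
For every $n\ge4$ there is a scalar invariant $P$ with the following two
properties.
\begin{enumerate}
\item On every closed Riemannian $n$-manifold, $\int_MP\,dV\ge\Vol(M)$.
\item For every natural vector field $X$ there is a closed Riemannian
$n$-manifold with a point at which $P+\dv X\le-1$.
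\end{enumerate}
Moreover, the point can be chosen so that $|\nabla^k\Rm|\le C^{k+1}k!$
there for all $k$, with $C$ independent of $X$.
\end{theorem}

The last sentence shows that the failure is not caused by the growth of
$P$ or $X$ at large curvature. We will deduce Theorem \ref{main} from a
dual statement. Let $\mathcal P$ be the algebra of scalar invariants in
dimension $n$, and put $\Av_M(f)=\Vol(M)^{-1}\int_Mf\,dV$.

\begin{theorem}\label{dual}
For every $n\ge4$ there is an averaging functional $L$ over a compact
family of complete $n$-manifolds of bounded geometry, with the following
properties. One has $L(\dv X)=0$ for every natural vector field $X$. No
sequence of closed $n$-manifolds $M_i$ satisfies $\Av_{M_i}(P)\to L(P)$
for all $P\in\mathcal P$.
\end{theorem}

We note the limits of these results. The invariant $P$ comes from a
separation argument and is not explicit. We do not show that it can be
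taken of a single weight. We do not settle Question \ref{q} in dimensions
$2$ and $3$.

\subsection{Earlier work.}

We have not found Question \ref{q} in print for curvature, but its
analogues have been much studied. Integration by parts followed by a
pointwise test has been made into an algorithm for entropy estimates by
J\"ungel and Matthes \cite{JM}, and for variational problems in
\cite{CBFG} and \cite{F}. Fantuzzi and Tobasco \cite{FT} showed that such
bounds need not be sharp when the order of the added divergence is
restricted. For densities in dense graphs, Hatami and Norine \cite{HN}
showed that exact certificates need not exist, while Lov\'asz and Szegedy
\cite{LS} showed that they do exist after an arbitrarily small loss.
Theorem \ref{main} restricts neither the order nor the form of the
certificate, and it survives a loss.

For sparse graphs the corresponding question is the conjecture of Aldous
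and Lyons \cite{AL}. It was disproved by Bowen, Chapman, Lubotzky and
Vidick \cite{BCLV}, \cite{BCV}. Their theorem is the one deep result that
we use, and the idea of playing local certificates against finite models
is theirs. Unimodular random manifolds were introduced by Ab\'ert and
Biringer \cite{AB}, who also pose the Aldous--Lyons question for them. We
borrow from that theory the use of mass transport and of the geodesic
flow.

Thickening a graph to a manifold does not by itself give Theorem
\ref{dual}, for two reasons. First, curvature does not see which loops
close up, whereas the theorem of \cite{BCLV} is precisely about closed
loops. Second, the $M_i$ are arbitrary: we are given only their curvature
integrals, with no pointwise bound and no bound on the injectivity
radius.

\subsection{Outline of the paper.}

Section \ref{back} collects the known facts that we need. In section
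\ref{models} we turn each Schreier graph into an analytic manifold. A
surgery makes the relevant loops contractible, and peaks of the scalar
curvature record the graph. In section \ref{func} we construct $L$. In
section \ref{limits} we show that closed manifolds whose curvature
averages approach $L$ look, near most of their peaks, like quotients of
the universal covers of our models. In section \ref{concl} we extract
finite graphs from them and reach a contradiction.

\section{Background material.}\label{back}
\subsection{Definitions.}

The dimension $n\ge4$ is fixed. Closed manifolds need not be connected.
If $P\in\mathcal P$, then $|\nabla P|^2\in\mathcal P$.

We list the contractions (\ref{contr}) as $C_1,C_2,\dots$ and put
$\Phi=(C_1,C_2,\dots)$. This maps any Riemannian $n$-manifold to
$\mathbb R^{\mathbb N}$, which carries the product topology. By Weyl's
theorem \cite{W}, complete contractions span the polynomial
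$O(n)$-invariants of the tensors $\nabla^k\Rm$. Invariants separate the
orbits of a compact group. Hence:
\begin{equation}\label{weyl}
\begin{split}
&\text{if }\Phi(y)=\Phi(z),\text{ then some linear isometry }T_y\to T_z\\
&\text{carries }\nabla^k\Rm(y)\text{ to }\nabla^k\Rm(z)\text{ for every }k.
\end{split}
\end{equation}
(The compactness of $O(n)$ gives one isometry for all $k$ at once.)

For a free group $F$ with a given finite basis, $F_R$ denotes the set of
elements of word length at most $R$. An {\it invariant random subgroup}
of $F$ is a conjugation-invariant Borel probability measure on the space
of subgroups. For a finite nonempty $F$-set $V$, the law $\mu_V$ of the
stabilizer of a uniformly chosen point is an example. All actions of $F$
are right actions.

\subsection{Known facts.}

\begin{fact}[\cite{BCLV}, \cite{BCV}]\label{AL}
Some finitely generated free group $F$ has an invariant random subgroup
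$\mu$ that is not a weak limit of measures $\mu_V$.
\end{fact}

By the definition of the weak topology, there are then $R\ge1$ and
$\delta>0$ such that, for every finite nonempty $F$-set $V$,
\begin{equation}\label{gap}
\sum_{K\subset F_R}\big|\mu\{H:H\cap F_R=K\}-\mu_V\{H:H\cap F_R=K\}\big|\ge\delta .
\end{equation}
We fix $F,\mu,R,\delta$ for the rest of the paper, and put
$\eta=\min(\delta/8,1/25)$.

\begin{fact}\label{ricci}
Consider a family of complete $n$-manifolds on which each
$|\nabla^k\Rm|$ is uniformly bounded. On a common time interval each has
a complete Ricci flow $g(\tau)$ of bounded curvature \cite{S}, which is
unique \cite{CZ}. Each $|\nabla^k\Rm|$ remains uniformly bounded, so that
$g(\tau)\to g(0)$ uniformly in every $C^k$ as $\tau\to0$
\cite[Ch.~3]{MT}. For each sufficiently small $\tau>0$ there is a
constant $C$, uniform over the family, such that $g(\tau)$ satisfies
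\begin{equation}\label{bando}
|\nabla^k\Rm|\le C^{k+1}k!\quad\text{for all }k\ge0 .
\end{equation}
\end{fact}

The estimate (\ref{bando}) is Bando's \cite{B}, in the local form proven
by Kotschwar \cite{K}.

\begin{fact}[Cheeger--Gromov compactness; see {\cite[Ch.~5]{MT}}]\label{cg}
Let $(M_i,p_i)$ be complete connected pointed $n$-manifolds whose
injectivity radii at $p_i$ are bounded below. Suppose that
$\limsup_i\sup_{B(p_i,\rho)}|\nabla^k\Rm|<\infty$ for all $k$ and $\rho$.
Then a subsequence converges smoothly to a complete pointed $n$-manifold.
\end{fact}

We also record a standard form of analytic continuation.

\begin{lemma}\label{rigid}
Let $M$ and $Z$ be complete connected $n$-manifolds that satisfy
(\ref{bando}). If $\Phi(y)=\Phi(z)$ for some $y\in M$ and $z\in Z$, then
there is a Riemannian covering $\widetilde M\to Z$, where $\widetilde M$
is the universal cover of $M$.
\end{lemma}

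{\it Proof:} Identify the tangent spaces by (\ref{weyl}), and follow
corresponding unit speed geodesics with parallel frames. The $j$-th
derivative of a component of $\nabla^k\Rm$ is a component of
$\nabla^{k+j}\Rm$. It is therefore bounded by $C_k(2C)^jj!$, so the
components are real analytic in arclength. They have the same Taylor
series on the two manifolds, and so they agree along the whole geodesics.

We can repeat this argument at the endpoints. Thus the curvature tensors
agree along all corresponding broken geodesics, and the
Cartan--Ambrose--Hicks theorem \cite[Ch.~1]{CE} gives the covering.
$\Box$

\section{The model manifolds.}\label{models}
\subsection{Colored Schreier graphs.}

Let $m=|F_R|$. Let $\Omega$ be the set of isomorphism classes of triples
$\omega=(V,o,c)$, where $V$ is a transitive $F$-set, $o\in V$ is a root,
and $c:V\to\{1,\dots,m\}$ satisfies
\begin{equation}\label{color}
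c(xw)\ne c(x)\quad\text{whenever }w\in F_R\text{ and }xw\ne x .
\end{equation}
Two triples are close if they agree on a large ball about the root. This
makes $\Omega$ a compact metrizable space, on which $F$ acts by moving the
root.

There is an $F$-invariant probability measure $\nu$ on $\Omega$ for which
$\Stab(o)$ has law $\mu$. To see this, sample $H$ from $\mu$, put
$V=H\backslash F$, and give the vertices independent uniform numbers in
$[0,1]$. Call $x$ and $xw\neq x$ adjacent when $w\in F_R$. Each vertex has
fewer than $m$ neighbors. Give each vertex the least color not used by
its neighbors with smaller numbers. This rule is almost surely well
defined, because the expected number of decreasing paths of length $k$
from a vertex is at most $m^k/(k+1)!$.

We write $\mathbb E$ for the $\nu$-expectation. Invariance gives the mass
transport principle (\cite{AL}, \cite{AGV}):
\begin{equation}\label{mtp}
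\mathbb E\sum_{y\in V}T(o,y)=\mathbb E\sum_{y\in V}T(y,o).
\end{equation}
Here $T$ is any measurable function of a colored graph and two of its
vertices, invariant under isomorphism, for which the sums are absolutely
integrable.

The {\it label} of a vertex $x$ is the pair $a=(c(x),\Stab(x)\cap F_R)$.
We write $K(a)$ for its second entry, and $\nu_a$ for the probability
that the root has label $a$. There are finitely many labels.

\subsection{The surgery.}

Let $N$ be a connected sum of copies of $S^1\times S^{n-1}$ with
$\pi_1(N,p_0)=F$. Represent the basis of $F$ by embedded loops that meet
only at $p_0$. For each $w\in F_R\setminus\{1\}$ choose an embedded circle
in the free homotopy class of $w$, with a closed tubular neighborhood
$T_w\cong S^1\times D^{n-1}$. We take the tubes disjoint from each other
and from the loops.

Fix a metric on $N$. Scale it so that, for each point $p$ of the loops,
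the injectivity radius at $p$ exceeds $10$ and $B(p,10)$ misses the
tubes. Subdivide the loops into arcs of length at most $1$. We call the
points of subdivision, including $p_0$, the {\it positions}. For each $w$,
fix a metric on $D^2\times S^{n-2}$ that joins smoothly to the metric of
$N\setminus\operatorname{int}T_w$ along the boundary. Let $A$ bound $|S|$
on $N$ and on these pieces.

Each $\omega=(V,o,c)$ determines a covering $N_\omega\to N$ whose fiber
over $p_0$ is $V$. Whenever a component of the preimage of a tube $T_w$
maps to $T_w$ with degree one, we replace it by $D^2\times S^{n-2}$. Call
the resulting complete connected manifold $M_\omega$.

\begin{lemma}\label{contractible}
Let $x\in V$ and $w\in F_R$ satisfy $xw=x$. Then the lift at $x$ of the
loop that spells $w$ is contractible in $M_\omega$.
\end{lemma}

{\it Proof:} We may assume $w\neq1$. In $N$ the loop is freely homotopic
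to a circle $S^1\times\{\mathrm{pt}\}\subset\partial T_w$. Since $n\ge4$,
the homotopy can be chosen to miss the cores of all the tubes, and hence
their interiors. Its lift to $N_\omega$ starts at a closed loop. It
therefore ends on the boundary of a tube of degree one, and the final
circle bounds $D^2\times\{\mathrm{pt}\}$ in $M_\omega$. $\Box$

\subsection{The marks.}

Each point of $M_\omega$ over a position receives a {\it tag}. Over a
position $p\ne p_0$ the tag is $p$. Over $p_0$ the tag is the label of the
vertex. Thus a tag determines its position. We assign to the finitely
many tags $t$ distinct integers $\lambda_t\ge A+2$.

Choose a smooth radial function $u$, compactly supported in the unit ball
of $\mathbb R^n$, with $\int u=0$ and $u(0)=1$. We require that $0$ be a
nondegenerate maximum and the only critical point in $\{u>0\}$. The
equation $-2(n-1)\Delta f_0=u$ has a radial solution $f_0$ supported in
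the unit ball.

About each point $p$ with tag $t$, we multiply the metric by $e^{2f}$,
where in normal coordinates $y$
$$f(y)=r^2\,(\lambda_t-S(p))\,f_0(y/r).$$
The new scalar curvature is
$e^{-2f}\big(S-2(n-1)\Delta f-(n-1)(n-2)|\nabla f|^2\big)$. As a function
of $y/r$, it converges smoothly as $r\to0$ to $S(p)+(\lambda_t-S(p))u$.
We fix a small $r$ and denote the new metric by $g^0_\omega$. It has the
following properties.

\begin{itemize}
\item[(M1)] Every critical point of $S$ with $S\ge A+1$ is a nondegenerate
maximum. There is exactly one in each modified ball, and there are no
others. It lies within $1/100$ of the center, and its value is within
$1/8$ of $\lambda_t$, where $t$ is the tag of the center.
\item[(M2)] Lengths of curves differ from those before the modification
by a factor between $0.9$ and $1.1$.
\end{itemize}

\begin{definition}
In any Riemannian $n$-manifold, a {\rm mark} with tag $t$ is a critical
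point of $S$ at which $|S-\lambda_t|<1/4$. Its position is the position of
$t$.\end{definition}

\subsection{The smoothing.}

We write $\chi_a$ for a function that will count the marks whose tag is
the label $a$. The constants in its definition are chosen in the
following order.

The metrics $g^0_\omega$ are assembled from finitely many pieces, so Fact
\ref{ricci} applies to them. Choose $\tau_0>0$ so that it applies on
$[0,\tau_0]$ and (M1), (M2) persist there. Choose $\kappa>0$ with
$\nabla^2S\le-3\kappa g$ at all marks of the $g^0_\omega$. Let $b$ bound
$|\nabla^3\Rm|$ for all $\omega$ and all $\tau\le\tau_0$. Choose $\Lambda$
so that $|\nabla^3\Rm|\le b+1$ implies $|\nabla^3S|\le\Lambda$, and put
$r_*=\kappa/(4\Lambda)$.

Next choose $0<\beta<\kappa r_*/2$ so small that the following holds for
the metrics $g^0_\omega$ and all labels $a$. Every point with
$|S-\lambda_a|\le1/3$ and $|\nabla S|\le2\beta$ lies within $1/5$ of a
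mark with tag $a$, and satisfies $\nabla^2S\le-\frac52\kappa g$. This is
possible by (M1), since there are only finitely many kinds of modified
balls.

Put $\chi_a=h_a(S,|\nabla S|)$. Here $h_a\ge0$ is continuous, vanishes
unless $|S-\lambda_a|\le1/4$ and $|\nabla S|\le\beta$, and is normalized
so that, for $g^0_\omega$, the integral of $\chi_a$ over the unit ball
about a mark with tag $a$ is $1$.

Finally, let $g_\omega$ be the Ricci flow of $g^0_\omega$ at a small time
$\tau\in(0,\tau_0]$, the same for all $\omega$. From now on $M_\omega$
carries the metric $g_\omega$, and we call it a {\it model}. If $\tau$ is
small enough, the models satisfy (M1), (M2), (\ref{bando}) and:

\begin{itemize}
\item[(M3)] Every point with $|S-\lambda_a|\le1/4$ and
$|\nabla S|\le\beta$ lies within $1/4$ of a mark with tag $a$, and
satisfies $\nabla^2S\le-2\kappa g$.
\item[(M4)] If $p$ is a mark with tag $a$, then
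$\big|\int_{B(p,1)}\chi_a\,dV-1\big|<\eta$.
\end{itemize}

By the uniqueness in Fact \ref{ricci}, $g_\omega$ does not depend on the
root. It also depends continuously on $\omega$, smoothly on compact sets.
Indeed, if $\omega_j\to\omega$, the initial metrics agree on larger and
larger balls. By the uniform bounds the flows subconverge, and by
uniqueness every limit is the flow of $g^0_\omega$. Every point of a model
lies within a fixed distance of a vertex. It follows that
$$\mathcal S=\{\Phi(y):\ y\in M_\omega,\ \omega\in\Omega\}$$
is compact.

\subsection{Reading the graph from the metric.}

The following rule makes sense in any Riemannian $n$-manifold. Suppose we
are at a mark with position $p$, and let $p'$ be an adjacent position on
one of the subdivided loops. The {\it step} toward $p'$ is defined if
there is exactly one mark with position $p'$ within distance $3$, and it
leads to that mark.

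A {\it base mark} is a mark with position $p_0$. For a base mark $x$ and a
reduced word $w$, we define $x\cdot w$ by taking the steps along the loops
that spell $w$, provided that all these steps are defined.

\begin{lemma}\label{read}
Suppose that $\widetilde M_\omega\to Z$ is a Riemannian covering. Then the
following hold in $Z$.
\begin{enumerate}
\item Distinct marks with the same position are at distance more than $8$.
Every step is defined, has length less than $2$, and is undone by the
opposite step.
\item Every critical point of $S$ with $S\ge A+1$ is a nondegenerate
maximum whose value is within $1/8$ of some $\lambda_t$. Properties (M3)
and (M4) hold.
\item If $x$ is a base mark with tag $a$ and $w\in F_R$, then $x\cdot w=x$
if and only if $w\in K(a)$.
\end{enumerate}
\end{lemma}

{\it Proof:} For a position $p$, the ball $B(p,10)\subset N$ is simply
connected and untouched by the surgery. Its preimage in
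$\widetilde M_\omega$ is thus a disjoint union of copies of it. Each copy
contains exactly one mark with position $p$, near its center. By (M1) and
(M2), a path of length at most $8$ from this mark stays in the copy, and
the marks at the other ends of the adjacent arcs are at distance less
than $2$. This proves the first claim for $\widetilde M_\omega$.

Now $Z$ is a quotient of $\widetilde M_\omega$ by a group of isometries
acting freely. Marks and tags are defined by the metric, so the marks of
$\widetilde M_\omega$ are exactly the preimages of those of $Z$, with the
same tags. The first claim descends to $Z$, and steps commute with the
projection. A nontrivial deck transformation moves each mark by more than
$8$. Hence unit balls about marks project injectively, and the second
claim follows. These remarks apply in particular to $Z=M_\omega$, where
the steps reproduce the action of $F$ on $V$.

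For the third claim, lift $x$ to $\tilde x\in\widetilde M_\omega$, and let
$v\in V$ be the corresponding vertex. It has label $a$. If $w\in K(a)$,
then $vw=v$, and Lemma \ref{contractible} gives $\tilde x\cdot w=\tilde x$.
Hence $x\cdot w=x$. If $w\notin K(a)$, then $vw\ne v$, and by
(\ref{color}) the two vertices have different labels. So $x\cdot w$ and
$x$ have different tags. $\Box$

\section{The averaging functional.}\label{func}

Let $d^0$ be the distance of $g^0_\omega$. Choose $D$ so that every point
of every model is within $d^0$-distance $D$ of a vertex. For $x\in V$ put
$$\varphi_x=\frac{(2D-d^0(x,\cdot))_+}{\sum_{y\in V}(2D-d^0(y,\cdot))_+}.$$
These functions form a partition of unity. They are uniformly Lipschitz,
and their supports have bounded diameter and bounded overlap. For a
continuous invariant function $f$ of finitely many of the tensors
$\nabla^k\Rm$, we define
\begin{equation}\label{L}
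L(f)=\frac1{v_0}\,\mathbb E\int_{M_\omega}\varphi_o\,f\,dV,\qquad
v_0=\mathbb E\int_{M_\omega}\varphi_o\,dV .
\end{equation}
This is an average with respect to a probability measure, under which the
law of $\Phi$ is supported in $\mathcal S$.

\begin{lemma}\label{Lprop}
For every natural vector field $X$ we have $L(\dv X)=0$. For every label
$a$,
\begin{equation}\label{density}
(1-\eta)\,\nu_a\le v_0\,L(\chi_a)\le(1+\eta)\,\nu_a .
\end{equation}
\end{lemma}

{\it Proof:} The field $X$ is uniformly bounded on the models. We
integrate by parts and apply (\ref{mtp}):
\begin{align*}
v_0L(\dv X)&=-\mathbb E\int X(\varphi_o)\,dV
=-\mathbb E\sum_y\int\varphi_y\,X(\varphi_o)\,dV\\
&=-\mathbb E\sum_y\int\varphi_o\,X(\varphi_y)\,dV=0 .
\end{align*}
The last equality holds because $\sum_y\varphi_y=1$.

Let $B_y$ be the unit ball about the mark at the vertex $y$. These balls
are disjoint. By (M3), $\chi_a$ vanishes outside those $B_y$ for which $y$
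has label $a$. Applying (\ref{mtp}) to
$T(x,y)=\int_{B_y}\varphi_x\chi_a\,dV$ gives
$v_0L(\chi_a)=\mathbb E\int_{B_o}\chi_a\,dV$. Now (\ref{density}) follows
from (M4). $\Box$

\section{From curvature integrals to limit manifolds.}\label{limits}

We now suppose, aiming at a contradiction, that there are closed
$n$-manifolds $M_i$ with
\begin{equation}\label{hyp}
\Av_{M_i}(P)\longrightarrow L(P)\quad\text{for every }P\in\mathcal P .
\end{equation}
Then all joint moments of the coordinates of $\Phi$ converge to those of a
compactly supported law. By the method of moments, the laws of $\Phi$ on
the $M_i$ converge weakly to its law under $L$. In particular
\begin{equation}\label{chi}
\Av_{M_i}(\chi_a)\longrightarrow L(\chi_a).
\end{equation}

\subsection{The pointwise bounds.}

Put $f_k=|\nabla^k\Rm|^2$, and let $b_k$ be the maximum of $f_k$ over all
models.

\begin{lemma}\label{good}
There are measurable sets $G_i\subset M_i$ with
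$\Vol(G_i)/\Vol(M_i)\to1$ and the following property. For every sequence
$x_i\in G_i$, the distance from $\Phi(x_i)$ to $\mathcal S$ tends to $0$,
and
$$\limsup_{i\to\infty}\ \sup_{B(x_i,\rho)}f_k\le b_k\quad\text{for all }k\text{ and }\rho .$$
\end{lemma}

{\it Proof:} The assertion about $\Phi(x_i)$ follows from weak
convergence. For the rest, fix $k$, $\rho$ and $0<\epsilon<1$. By a
diagonal argument it suffices to show that, for large $i$, we have
$\sup_{B(x,\rho)}f_k\le b_k+\epsilon$ for all $x$ outside a set of
relative volume at most $\epsilon$.

For every $j$, weak convergence and the boundedness of $\Av_{M_i}(f_j^2)$
give $\Av_{M_i}\big((f_j-b_j)_+\big)\to0$. Also
$\Av_{M_i}(|\nabla f_j|^{2n})$ is bounded, because
$|\nabla f_j|^{2n}\in\mathcal P$.

Let $B_\rho\subset T_xM_i$ be the Euclidean ball of radius $\rho$. The
geodesic flow preserves the Liouville measure. Thus for every continuous
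function $h$,
\begin{equation}\label{liouville}
\int_{M_i}\int_{B_\rho}h(\exp_xv)\,dv\,dV(x)=|B_\rho|\int_{M_i}h\,dV .
\end{equation}
By (\ref{liouville}) and Markov's inequality, there are a constant $C_1$
and numbers $\epsilon_i\to0$ as follows. For large $i$ and all $x$ outside
a set of relative volume at most $\epsilon$, we have $f_0(x)\le b_0+1/2$
and
\begin{equation}\label{markov}
\int_{B_\rho}|\nabla f_j|^{2n}(\exp_xv)\,dv\le C_1,\qquad
\int_{B_\rho}(f_j-b_j)_+(\exp_xv)\,dv\le\epsilon_i
\end{equation}
for $j=0$ and $j=k$.

Fix such a point $x$ and put $u_j=f_j\circ\exp_x$. Let $\sigma\in(0,\rho]$
be the largest radius for which $u_0\le b_0+1$ on $B_\sigma$. The Jacobi
equation bounds $|d\exp_x|$ on $B_\sigma$ in terms of $n$, $b_0$ and
$\rho$. Only this upper bound is needed, so conjugate points do no harm.
By (\ref{markov}), the Euclidean gradient of $u_j$ is bounded in
$L^{2n}(B_\sigma)$. Morrey's inequality, whose constant does not depend on
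the radius of the ball, gives
\begin{equation}\label{morrey}
|u_j(v)-u_j(v')|\le C_2|v-v'|^{1/2}\quad\text{on }\overline B_\sigma ,
\end{equation}
with $C_2$ independent of $i$, $x$ and $\sigma$.

If $\sigma<\rho$, then $u_0=b_0+1$ somewhere on $\partial B_\sigma$, while
$u_0(0)\le b_0+1/2$. Hence in all cases
$\sigma\ge\min(\rho,(2C_2)^{-2})$.

Suppose that $u_j\ge b_j+\epsilon$ at some point of $\overline B_\sigma$.
By (\ref{morrey}) and the lower bound for $\sigma$, we then have
$u_j\ge b_j+\epsilon/2$ on a subset of $B_\sigma$ whose measure is bounded
below independently of $i$ and $x$. For large $i$ this contradicts
(\ref{markov}). So $u_j<b_j+\epsilon$ on $\overline B_\sigma$. The case
$j=0$ shows that $\sigma=\rho$. The case $j=k$ then gives our claim,
because $\exp_x(B_\rho)=B(x,\rho)$. $\Box$

\subsection{The limits.}

\begin{proposition}\label{limit}
Let $a$ be a label, and let $x_i\in G_i$ satisfy $\chi_a(x_i)>0$ along a
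sequence of indices $i\to\infty$. Then a subsequence of the components
$(M_i,x_i)$ converges smoothly to a complete manifold $(Z,z)$. For some
$\omega$ there is a Riemannian covering $\widetilde M_\omega\to Z$.
\end{proposition}

{\it Proof:} Passing to a subsequence, we have $\Phi(x_i)\to\Phi(y)$ for a
point $y$ of some model $M_\omega$. This point satisfies the hypothesis of
(M3). The eigenvalues of $\nabla^2S$ depend continuously on $\Phi$, so
$\nabla^2S\le-\frac32\kappa g$ at $x_i$ for large $i$. By Lemma \ref{good}
we also have $|\nabla^3S|\le\Lambda$ on $B(x_i,2r_*)$ for large $i$. Since
$2r_*\Lambda=\kappa/2$, we get
\begin{equation}\label{concave}
\nabla^2S\le-\kappa g\quad\text{on }B(x_i,2r_*).
\end{equation}

We claim that the $M_i$ do not collapse near $x_i$. At the end of any
geodesic of length $r_*$ from $x_i$,
$$S\le S(x_i)+\beta r_*-\tfrac12\kappa r_*^2<S(x_i).$$
So $S$ attains its maximum over the closed ball of radius $r_*$ at an
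interior point $p_i$. By (\ref{concave}), $S$ decreases strictly along
every geodesic from $p_i$ up to length $r_*$. Hence there is no geodesic
loop at $p_i$ of length at most $r_*$. Together with the curvature bound,
this bounds the injectivity radius at $p_i$ from below.

Fact \ref{cg} and Lemma \ref{good} now give a complete limit $Z$, in which
a subsequence of the $x_i$ converges to a point $z$. On all of $Z$ we have
$f_k\le b_k$ for every $k$. Thus $Z$ satisfies (\ref{bando}). Since
$\Phi(z)=\Phi(y)$, Lemma \ref{rigid} gives the covering. $\Box$

\section{Conclusion.}\label{concl}
\subsection{The finite actions.}

For each label $a$, let $U_i^a$ be the set of marks $p\in M_i$ with tag $a$
such that $B(p,1)$ meets $G_i\cap\{\chi_a>0\}$. Put $U_i=\bigcup_aU_i^a$,
and let $V_i$ be the set of all marks $p\cdot w$ with $p\in U_i$ and
$w\in F_R$.

\begin{lemma}\label{finite}
For all large $i$ the following hold.
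\begin{enumerate}
\item Every point of $G_i\cap\{\chi_a>0\}$ lies within distance less than
$1$ of a mark in $U_i^a$.
\item Let $p\in U_i^a$ and $w\in F_R$. Then $p\cdot w$ is defined, and
$p\cdot w=p$ if and only if $w\in K(a)$.
\item Let $p\in V_i$ have tag $a$, and let $s$ be a basis element of $F$
or the inverse of one. Then $p\cdot s$ is defined and
$(p\cdot s)\cdot s^{-1}=p$. No other base mark lies within distance $7$ of
$p$, and
$$\Big|\int_{B(p,1)}\chi_a\,dV-1\Big|\le2\eta .$$
\end{enumerate}
\end{lemma}

{\it Proof:} Each assertion concerns a ball of fixed radius about a point
of $G_i\cap\{\chi_{a'}>0\}$, for some label $a'$. If one of them failed for
infinitely many $i$, we could apply Proposition \ref{limit} to these
points and obtain a smooth limit $Z$, to which Lemma \ref{read} applies.

By the second part of that lemma, the marks of $Z$ are nondegenerate, and
no critical value of $S$ lies at the boundary of an interval
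$|S-\lambda_t|<1/4$. So on compact sets, and for large $i$, the marks of
$M_i$ correspond bijectively to those of $Z$, with the same tags.
Distances and the integrals of the $\chi_a$ converge. By the first part of
Lemma \ref{read}, the distance from a mark of $Z$ to a mark with an
adjacent position is either less than $2$ or more than $6$. Hence steps in
$M_i$ correspond to steps in $Z$. All three assertions now follow from
Lemma \ref{read}, a contradiction. $\Box$
\medskip

In particular $V_i$ is finite, and the unit balls about its points are
disjoint. Let $V_i^a$ be its subset of marks with tag $a$. Lemma
\ref{finite} gives
\begin{equation}\label{count}
(1-2\eta)\,|V_i^a|\le\int_{M_i}\chi_a\,dV,\qquad
\int_{G_i}\chi_a\,dV\le(1+2\eta)\,|U_i^a| .
\end{equation}
If $p\in V_i^a\setminus U_i^a$, then $\chi_a$ vanishes on $B(p,1)\cap G_i$.
Since $\chi_a$ is bounded, it follows that
\begin{equation}\label{few}
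(1-2\eta)\,|V_i^a\setminus U_i^a|\le\int_{M_i\setminus G_i}\chi_a\,dV=o(\Vol(M_i)).
\end{equation}
Combining (\ref{count}) with (\ref{chi}) and (\ref{density}), we find
\begin{equation}\label{freq}
\frac{1-\eta}{1+2\eta}\,\nu_a-o(1)\le\frac{v_0\,|V_i^a|}{\Vol(M_i)}
\le\frac{1+\eta}{1-2\eta}\,\nu_a+o(1).
\end{equation}
So $V_i$ is nonempty for large $i$, and $|V_i|$ is comparable to
$\Vol(M_i)$. For $\eta\le1/25$, the ratio of the two constants in
(\ref{freq}) is at most $1+7\eta$. Therefore
\begin{equation}\label{tv}
\sum_a\Big|\frac{|V_i^a|}{|V_i|}-\nu_a\Big|\le7\eta+o(1).
\end{equation}

For each basis element $s$ of $F$, the map $p\mapsto p\cdot s$ is injective
on the set of $p\in V_i$ with $p\cdot s\in V_i$. We extend it arbitrarily
to a permutation of $V_i$. This makes $V_i$ a finite $F$-set.

Let $p\in U_i^a$ and $w\in F_R$. For each prefix $w'$ of $w$, the mark
$p\cdot w'$ lies in $V_i$. By the third part of Lemma \ref{finite}, the new
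action of $w$ therefore takes $p$ to $p\cdot w$. By the second part,
$$\Stab(p)\cap F_R=K(a).$$
By (\ref{few}), this applies to all but $o(|V_i|)$ points of $V_i$. The
$\nu$-law of $K(a)$ is the $\mu$-law of $H\cap F_R$. So by (\ref{tv}) the
left hand side of (\ref{gap}), for $V=V_i$, is at most $7\eta+o(1)$. Since
$7\eta<\delta$, this contradicts (\ref{gap}).

Hence no sequence satisfies (\ref{hyp}). Together with Lemma \ref{Lprop},
this proves Theorem \ref{dual}. $\Box$

\subsection{The proof of Theorem \ref{main}.}

Give the space of linear functionals on $\mathcal P$ the topology of
pointwise convergence. It is locally convex, and its dual is $\mathcal P$.
It is metrizable, because $\mathcal P$ has countable dimension. Let
$\mathcal K$ be the closure of the set of functionals $\Av_M$, with $M$ a
closed $n$-manifold. Disjoint unions of many copies of two manifolds
approximate any convex combination of their functionals, so $\mathcal K$
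is convex.

By Theorem \ref{dual}, $L\notin\mathcal K$. The Hahn--Banach theorem gives
$P\in\mathcal P$ with
$$L(P)<\inf_M\Av_M(P).$$
After multiplying $P$ by a positive constant and adding a constant, we may
assume that $L(P)=-1$ and that $\Av_M(P)\ge1$ for every closed $M$. This is
the first claim of Theorem \ref{main}.

Now let $X$ be any natural vector field. By Lemma \ref{Lprop},
$L(P+\dv X)=-1$. Since $L$ is an average, we have $P+\dv X\le-1$ at some
point of some model, and (\ref{bando}) holds at that point. A small
neighborhood of this point embeds isometrically in $S^n$, for a suitable
metric on $S^n$. This gives the second claim and the last sentence of the
theorem. $\Box$

\begin{thebibliography}{99}

\bibitem{AB} M. Ab\'ert, I. Biringer, \emph{Unimodular measures on the
space of all Riemannian manifolds}, Geom. Topol. 26 (2022).

\bibitem{AGV} M. Ab\'ert, Y. Glasner, B. Vir\'ag, \emph{Kesten's theorem
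for invariant random subgroups}, Duke Math. J. 163 (2014).

\bibitem{AL} D. Aldous, R. Lyons, \emph{Processes on unimodular random
networks}, Electron. J. Probab. 12 (2007).

\bibitem{B} S. Bando, \emph{Real analyticity of solutions of Hamilton's
equation}, Math. Z. 195 (1987).

\bibitem{BCLV} L. Bowen, M. Chapman, A. Lubotzky, T. Vidick, \emph{The
Aldous--Lyons Conjecture I: Subgroup Tests}, arXiv:2408.00110.

\bibitem{BCV} L. Bowen, M. Chapman, T. Vidick, \emph{The Aldous--Lyons
Conjecture II: Undecidability}, arXiv:2501.00173.

\bibitem{CE} J. Cheeger, D. Ebin, \emph{Comparison Theorems in Riemannian
Geometry}, North-Holland, 1975.

\bibitem{CZ} B.-L. Chen, X.-P. Zhu, \emph{Uniqueness of the Ricci flow on
complete noncompact manifolds}, J. Differential Geom. 74 (2006).

\bibitem{CBFG} A. Chernyavsky, J. Bramburger, G. Fantuzzi, D. Goluskin,
\emph{Convex relaxations of integral variational problems: pointwise dual
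relaxation and sum-of-squares optimization}, arXiv:2110.03079.

\bibitem{F} G. Fantuzzi, \emph{Verification of some functional
inequalities via polynomial optimization}, arXiv:2201.00362.

\bibitem{FT} G. Fantuzzi, I. Tobasco, \emph{Sharpness and non-sharpness of
occupation-measure bounds for integral variational problems}, preprint
(2022).

\bibitem{G} P. Gilkey, \emph{Local invariants of an embedded Riemannian
manifold}, Ann. of Math. 102 (1975).

\bibitem{HN} H. Hatami, S. Norine, \emph{Undecidability of linear
inequalities in graph homomorphism densities}, J. Amer. Math. Soc. 24
(2011).

\bibitem{JM} A. J\"ungel, D. Matthes, \emph{An algorithmic construction of
entropies in higher-order nonlinear PDEs}, Nonlinearity 19 (2006).

\bibitem{K} B. Kotschwar, \emph{A local version of Bando's theorem on the
real-analyticity of solutions to the Ricci flow}, Bull. London Math. Soc.
45 (2013).

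\bibitem{LS} L. Lov\'asz, B. Szegedy, \emph{Random graphons and a weak
Positivstellensatz for graphs}, J. Graph Theory 70 (2012).

\bibitem{MT} J. Morgan, G. Tian, \emph{Ricci Flow and the Poincar\'e
Conjecture}, Clay Mathematics Monographs 3, 2007.

\bibitem{S} W.-X. Shi, \emph{Deforming the metric on complete Riemannian
manifolds}, J. Differential Geom. 30 (1989).

\bibitem{W} H. Weyl, \emph{The Classical Groups}, Princeton University
Press, 1946.

\end{thebibliography}
\end{document}
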